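\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\GG}{\mathcal G}
\newcommand{\DD}{\mathcal D}
\newcommand{\AAA}{\mathcal A}
\newcommand{\RRR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\pa}{\partial}
\newcommand{\Ot}{\widetilde O}
\newcommand{\av}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Oscillatory orbits in the restricted elliptic planar three body problem: all eccentricities and full Hausdorff dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
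\maketitle

\begin{abstract}
In the restricted planar elliptic three body problem, a massless particle is attracted by two primaries that move on Keplerian ellipses. An orbit is oscillatory if it is unbounded without tending to infinity. Such orbits were known to exist for small eccentricity.

We prove that, for all masses of the primaries and every eccentricity in $(0,1)$, the orbits that are oscillatory both in the past and in the future form a set of full Hausdorff dimension. We also prove that all sixteen combinations of past and future final motions occur.
\end{abstract}

\tableofcontents

\section{Introduction}

Identify the plane with $\CC$. The primaries have masses $m_1=1-\mu$ and $m_2=\mu$, with $\mu\in(0,1/2]$. Their positions are $q_1=-\mu q_0$ and $q_2=(1-\mu)q_0$, where
\[
q_0(t)=\cos E-e_0+i\sqrt{1-e_0^2}\,\sin E,\qquad t=E-e_0\sin E,
\]
and $e_0$ is the eccentricity. The restricted planar elliptic three body problem (RPE3BP) is the system with Hamiltonian
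\begin{equation}\label{ham}
H(q,p,t)=\frac{|p|^2}{2}-\frac{m_1}{|q-q_1(t)|}-\frac{m_2}{|q-q_2(t)|}.
\end{equation}
We identify an orbit with its initial condition $(q,p)\in\RR^4$ at $t=0$, and we denote the time $2\pi$ map by $\mathcal P$.

The aim of this paper is to construct oscillatory orbits of \eqref{ham} with no smallness assumption on $\mu$ or $e_0$, and to show that they are abundant. The only small parameter is the inverse of the angular momentum of the particle.

\subsection{Final motions in the three body problem}

In the restricted setting, Chazy's classification \cite{Ch} has four types of behavior as $t\to\pm\infty$:
\begin{itemize}
\item $H^\pm$ (hyperbolic): $|q|\to\infty$ and $|\dot q|$ has a positive limit.
\item $P^\pm$ (parabolic): $|q|\to\infty$ and $|\dot q|\to0$.
\item $B^\pm$ (bounded): $\limsup|q|<\infty$.
\item $OS^\pm$ (oscillatory): $\liminf|q|<\limsup|q|=\infty$.
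\end{itemize}
Sitnikov \cite{Si} found the first oscillatory orbits. Alekseev and Moser explained them through symbolic dynamics \cite{Al,Mo}. In the circular problem, $e_0=0$, they were obtained by Llibre and Sim\'o \cite{LS} for small $\mu$, and by Guardia, Mart\'in and Seara \cite{GMS} for every $\mu$.

Early work in higher dimension is due to Robinson \cite{Ro} and Xia \cite{Xi}. The starting point of this paper is the theorem of Guardia, Mart\'in, Sabbagh and Seara \cite{GMSS}: $OS^+$ and $OS^-$ are nonempty if $0<e_0<e_0^*(\mu)$. Those authors expected the same for every eccentricity, and they noted that their method does not reach $OS^-\cap OS^+$.

Guardia, Mart\'in, Paradela and Seara \cite{GMPS} then constructed two-sided oscillatory orbits in the unrestricted planar problem, with masses not all equal. They remarked that their tools would also give such orbits in the setting of \cite{GMSS}. For arbitrary eccentricity, Chen and Yu \cite{CY} obtain hyperbolic and parabolic solutions variationally. We know of no earlier proof that oscillatory orbits exist for all $\mu$ and $e_0$.

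A conjecture of Kolmogorov and Alekseev says that oscillatory orbits have Lebesgue measure zero \cite{Al}. The best results on their abundance are those of Gorodetski and Kaloshin \cite{GK}; see also \cite{GMP}. They prove full Hausdorff dimension in the Sitnikov problem and in energy levels of the circular problem, for Baire generic parameters in certain open sets. Both models reduce to surface maps, and the proof uses homoclinic tangencies.

\subsection{Arnold diffusion and the size of the eccentricity}

The sets $P^\pm$ are the stable and unstable manifolds of a cylinder of fixed points of $\mathcal P$ at infinity. At large angular momentum $G$ their splitting is exponentially small. It was computed in \cite{DKRS} for exponentially small $\mu$ and $e_0=O(G^{-1})$, and in \cite{GPS} for $\mu\ne1/2$ and $e_0\le G^{-3}$. Both papers deduce Arnold diffusion. Diffusion for $\mu\neq1/2$ and arbitrary $e_0$ was announced in the abstract \cite{Pa}, but \cite{GPS} has the restriction just quoted. The blenders constructed by Guardia and Paradela \cite{GP} for the RPE3BP also require small eccentricity.

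For fixed $e_0$ and $G\to\infty$, infinitely many terms of the Melnikov potential compete, and they may cancel each other. Our proof does not require an asymptotic formula for the splitting at real points.

\subsection{Main result}

\begin{theorem}\label{main}
Let $\mu\in(0,1/2]$ and $e_0\in(0,1)$. For all $X,Y\in\{H,B,OS\}$, the Hausdorff dimensions of the Chazy classes of \eqref{ham} satisfy
\begin{gather*}
\dim(X^-\cap Y^+)=4,\\
\dim(P^-\cap Y^+)=\dim(X^-\cap P^+)=3,\qquad \dim(P^-\cap P^+)\ge2 .
\end{gather*}
In particular, all sixteen classes are nonempty, and $OS^-\cap OS^+$ has full Hausdorff dimension.
\end{theorem}

\begin{remark}
The theorem does not decide the Kolmogorov--Alekseev conjecture. For $P^-\cap P^+$ we prove only the lower bound. We do not treat $e_0=0$, for which see \cite{GMS,GK}.
\end{remark}

\subsection{Framework of the proof}

Consider orbits with angular momentum near $G_0\gg1$, and put $\eps=e^{-G_0^3/3}$. One passage near the primaries changes the energy by about $\eps$. An excursion lasting $N$ periods has energy of order $N^{-2/3}$, and the return map expands by about $\eps N^{5/3}$. If $N^{-2/3}$ is only slightly smaller than $\eps$, this expansion is only slightly larger than $N$, the number of available return times. The resulting Cantor sets therefore have dimension close to one.

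Two things are needed to use this count. The first is a periodic transition chain along which the splitting really has size $\eps$. We compute the splitting at complex values of the argument of the pericenter, and carry lower bounds back to the real domain by Cartan's estimate. The second is to keep the two center variables near the chain forever, starting from an open set of values. We do this by choosing, at each passage, one of two homoclinic channels.

Several ideas come from earlier work. The splitting potential and its transport equation follow Sauzin \cite{Sa} and \cite{GMS,GPS}. We solve that equation by quasiconformal uniformization, a standard device in holomorphic dynamics. Lemma~\ref{curve} is a form of Neishtadt's averaging \cite{Ne}, and Proposition~\ref{shil} is in the style of Shilnikov \cite{Sh}. Steering with two scattering maps goes back to \cite{Moe,LC,DKRS} and is related to the blender construction of \cite{GP}. Sparse long excursions that do not lower the dimension are used in \cite{GK}.

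Section~\ref{sec:inf} describes the invariant manifolds and constructs the chain. Section~\ref{sec:shadow} proves Theorem~\ref{main}. Section~\ref{sec:shil} studies the passage near infinity. The appendices contain the analysis of the splitting and two lemmas on holomorphic functions.

\section{The invariant manifolds of infinity}\label{sec:inf}

Let $(r,\vartheta)$ be polar coordinates, $\GG$ the angular momentum, and $h=|p|^2/2-1/r$ the Keplerian energy. A Keplerian motion is determined by $h$, the time of pericenter, and the pair $c=(\al,G)$ formed by the argument of the pericenter and the angular momentum. Along an orbit of $P^\pm$, the osculating pair $c$ has a limit $c^\pm$ as $t\to\pm\infty$.

The parameters $\mu,e_0$ are fixed, and the symbols $C,O,o,\asymp$ refer to $G_0\to\infty$. We use the following conventions.
\begin{itemize}
\item $f=\Ot(g)$ means $|f|\le e^{CG_0^{11/4}}|g|$, and $f\approx g$ means $f=\Ot(g)$ and $g=\Ot(f)$. Thus $\Ot(\eps^\nu)\to0$ for every fixed $\nu>0$.
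\item $\av{\cdot}$ is the average over a period.
\item In \emph{normalized units}, lengths are measured in units of $G_0^2$ and times in units of $G_0^3$.
\item A real-analytic function on a complex domain is holomorphic and real at real points. Complex solutions of \eqref{ham} are followed in real time.
\end{itemize}
We also use a fixed point principle. A holomorphic map from a ball in a Banach space into the concentric ball ten times smaller is a contraction on the latter, by Cauchy's estimate. Its unique fixed point depends holomorphically on parameters.

\subsection{The splitting potential}

Define
\begin{gather*}
\varkappa=\tfrac{3\pi}{2}\mu(1-\mu)\av{|q_0|^2},\qquad F(\zeta)=\sum_{j=1}^2m_j\av{e^{\zeta q_j(t)-it}},\\
\DD=\{(\al,G)\in\CC/2\pi\ZZ\times\CC:\ |\Im\al|<\log G_0,\ |G-G_0|<G_0/10\},\\
\DD_0=\{(\al,G)\in\DD:\ |\Im\al|<1,\ |G-G_0|<G_0^{1/2}\}.
\end{gather*}

\begin{theorem}\label{split}
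For large $G_0$ there is a real-analytic function $L(s,c)=\sum_kL_k(c)e^{iks}$ on $\{|\Im s|<20\}\times\DD$ with the following properties.
\begin{enumerate}
\item For $|s|<20$ and $c\in\DD_0$ there are points $\gamma^\pm(s,c)$, real-analytic in $(s,c)$, with the same position and radial velocity. In normalized units, both are $o(G_0^{-3})$-close to the state at $t=0$ of the parabola with elements $c$ and time of pericenter $s$. The orbit of $\gamma^\pm$ is parabolic as $t\to\pm\infty$, with $h=O((G_0^3+|t|)^{-2})$ for $\pm t\ge0$. The jump $D=h(\gamma^+)-h(\gamma^-)$ and the limits $c^\pm(s,c)$ satisfy
\begin{gather*}
D=(1+o(1))\,\pa_sL,\\
c^-=\big(\al,\ G-\pa_\al L+O(G_0^3)D\big),\qquad c^+=\big(\al-\pa_GL+O(G_0^3)D,\ G\big),
\end{gather*}
where the factors $1+o(1)$ and $O(G_0^3)$ are real-analytic.
\item On $\DD$,
\[
L_0=\frac{\varkappa}{3G^3}+O\big(G_0^{-4}+G_0^{-7}e^{4|\Im\al|}\big),\qquad
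|L_k|\le\big|e^{-G^3/3+CG_0^{5/2}}\big|^{|k|}\quad(k\ne0).
\]
\item For each fixed $Z$, uniformly for $c\in\DD$ with $|Ge^{-i\al}|\le Z$,
\[
e^{G^3/3}L_1(c)=e^{\chi(c)}\big(F(Ge^{-i\al})+o(1)\big),
\]
where $\chi$ is continuous and $\chi=O(G_0^{5/2})$.
\end{enumerate}
\end{theorem}

The proof is in Appendix~\ref{app:split}. Critical points of $s\mapsto L$ give orbits homoclinic to infinity, and the correspondence $c^-\mapsto c^+$ along them is the scattering map of \cite{DLS}.

\subsection{The averaged scattering map}

Replacing $L$ by $L_0$ gives
\[
\bar c^{\,-}(c)=(\al,G-\pa_\al L_0),\qquad \bar c^{\,+}(c)=(\al-\pa_GL_0,G).
\]
From now on $G_0$ is chosen so that $\omega=\varkappa G_0^{-4}$ equals $2\pi/Q$ for a large integer $Q$.

\begin{lemma}\label{curve}
There are a constant $\kappa>0$ and a real-analytic curve
\[
c(\phi)=(\al(\phi),G(\phi))=\big(\phi+a(\phi),\,G_0(1+g(\phi))\big),\qquad |\Im\phi|<W=\log(\kappa G_0),
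\]
with $a,g$ $2\pi$-periodic and bounded by $1/100$, such that for $|\Im\phi|\le1$ we have $a,g=O(G_0^{-1})$ and
\begin{equation}\label{inv}
\bar c^{\,+}(c(\phi))=\bar c^{\,-}(c(\phi+\omega))+O(\eps^3).
\end{equation}
\end{lemma}

\begin{proof}
Put $R=L_0-\varkappa/(3G^3)$ and $\nabla_\pm f=\pm(f(\cdot\pm\omega)-f)/\omega$. Without error term, \eqref{inv} reads $\nabla_+a=f_1-4g$, $\nabla_-g=f_2$, where
\[
f_1=(1+g)^{-4}-1+4g-\pa_GR/\omega,\qquad f_2=\pa_\al R/(G_0\omega).
\]
Let $\Pi$ be the projection onto the harmonics $0<|k|\le G_0^3$. The multipliers of $\nabla_\pm^{-1}\Pi$ are $O(1/|k|)$. By the Cauchy--Schwarz inequality on each horizontal circle, these operators are uniformly bounded in the supremum norm of the strip. Consider the map
\[
\tilde g=\nabla_-^{-1}\Pi f_2+\tfrac14\av{f_1},\qquad \tilde a=\nabla_+^{-1}\Pi(f_1-4\tilde g).
\]
By Theorem~\ref{split}(2), it sends the ball of radius $\theta\le1/100$ into the ball of radius $C(\theta^2+\kappa^4+G_0^{-1})$. For small $\theta$ and then small $\kappa$, it has a unique fixed point, which is real by symmetry.

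The fixed point consists of trigonometric polynomials of degree at most $G_0^3$, and
\[
\al(\cdot+\omega)-\al=-\av{\pa_GL_0}-\Pi\pa_GL_0,\qquad G-G(\cdot-\omega)=\Pi\pa_\al L_0 .
\]
Averaging the derivative of $L_0(c(\phi))$ gives
\[
0=\av{\pa_\al L_0}+\av{\al'\,(G-G(\cdot-\omega))}-\av{G'\,(\al(\cdot+\omega)-\al)}.
\]
The last two terms cancel after an integration by parts, so $\av{\pa_\al L_0}=0$. Hence \eqref{inv} holds up to harmonics $|k|>G_0^3$, which are $O(e^{-G_0^3})$ for $|\Im\phi|\le1$.

On this thinner strip the nonconstant harmonics of $a,g$ add up to $O(e^{-W})=O(G_0^{-1})$. Finally $\av a=0$, and $4\av g=\av{f_1}$ gives $\av g=O(G_0^{-1})$.
\end{proof}

\subsection{A periodic transition chain}

For real $c$, let $\AAA(c)=2|L_1(c)|$ be the amplitude of $L_1e^{is}+L_{-1}e^{-is}$.

\begin{proposition}\label{chain}
There is $\phi_0\in\RR$ such that, at all points $\phi_n=\phi_0+n\omega$,
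\[
\AAA(c(\phi))\approx\eps,\qquad \frac{d}{d\phi}\AAA(c(\phi))\approx\eps .
\]
\end{proposition}

\begin{proof}
The functions $M_\pm(\phi)=e^{G(\phi)^3/3}L_{\pm1}(c(\phi))$ are periodic and bounded by $e^{CG_0^{5/2}}$ for $|\Im\phi|<W$. They satisfy $M_-(\phi)=\overline{M_+(\bar\phi)}$.

By Lemma~\ref{zeros}, $F$ has a zero $\zeta_*$ with $|\zeta_*|>e^4/\kappa$. Fix a small circle around $\zeta_*$ on which $F\ne0$. The map $\phi\mapsto i\log(G(\phi)e^{-i\al(\phi)}/G_0)$ is within $3/100$ of the identity. So this circle is the image under $\phi\mapsto Ge^{-i\al}$ of a Jordan curve in $|\Im\phi|<W-3$. By Theorem~\ref{split}(3), on that curve $|M_+|\ge e^{-CG_0^{5/2}}$ and $e^{-\chi}M_+$ has nonzero winding number. Hence $M_+$ vanishes at a point $\phi_*$ inside it.

Lemma~\ref{cartan} now gives $\log|M_\pm|\ge-CG_0^{5/2}\log^2G_0$ on each of the circles $\Im\phi=0$ and $\Im\phi=\Im\phi_*$, outside a set of length $G_0^{-5}$. So $M=M_+M_-$ satisfies a bound of this form at some point within $G_0^{-3}$ of $\phi_*$. Put
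\[
\Upsilon=M'-2G^2G'M=e^{2G^3/3}\frac{d}{d\phi}(L_1L_{-1}).
\]
We have $M(\phi_*)=0$, and $G^2G'=O(G_0^3)$ for $|\Im\phi|<W-\frac12$. By Gronwall's inequality, $\Upsilon$ also satisfies a lower bound of this form at some point within $G_0^{-3}$ of $\phi_*$. Lemma~\ref{cartan}, on the strip of half-width $W-\frac12$, yields $\log|\Upsilon|\ge-CG_0^{5/2}\log^4G_0$ on the real circle, outside a set of length $G_0^{-5}$.

Since $Q=O(G_0^4)$, we can choose $\phi_0$ so that the $Q$ points $\phi_n$ avoid both real exceptional sets. At these points $M_+\approx1$ and $\Upsilon\approx1$. It remains to use $\AAA^2=4L_1L_{-1}$ and $G(\phi)=G_0+O(1)$.
\end{proof}

We write $\bar c_n=c(\phi_n)$. This sequence is $Q$-periodic.

\section{Shadowing orbits}\label{sec:shadow}

Write $z=(s,c)$ and let
\[
\mathcal B=\{z:\ |s|<15,\ |\Im\al|<1/2,\ |G-G_0|<G_0^{1/2}/2\}.
\]
Let $\gamma^\pm(z,\eta)$ be the point obtained from $\gamma^\pm(z)$ by changing the angular momentum, at fixed position and radial velocity, so that $h$ increases by $\eta$. The next statement plays the role of a Lambda lemma. It is proved in Section~\ref{sec:shil}.

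\begin{proposition}\label{shil}
For each integer $N\ge1/\eps$ there are real-analytic functions $\eta^\pm_N(z,z')$ and $R_N(z,z')$ on $\mathcal B^2$, all $\Ot(N^{-2/3})$ uniformly in $N$. For real $z,z'\in\mathcal B$ the following holds.
\begin{enumerate}
\item If $c^-(z')-c^+(z)=R_N(z,z')$, then $\mathcal P^N\gamma^+(z,\eta_N^+)=\gamma^-(z',\eta^-_N)$. The connecting arc has no collision, and $\max|q|\asymp N^{2/3}$ on it. If two such arcs share their initial point, or their final point, their values of $N$ differ by less than $10$.
\item $\pa_{z'}\eta^+_N$ and $\pa_z\eta^-_N$ are $\Ot(N^{-5/3})$, and $\pa_{s'}\eta_N^+\approx\pa_s\eta_N^-\approx N^{-5/3}$.
\item If $0<\eta\le\eps$, then $\gamma^\pm(z,\eta)\in H^\pm$.
\item For $|\eta|\le\eps$, the maps $(z,\eta)\mapsto\gamma^\pm(z,\eta)$ are local diffeomorphisms.
\end{enumerate}
\end{proposition}

Fix $0<\nu<1/10$ and put $\rho=\eps^\nu$. Let $N_*$ be a multiple of $10$ with $N_*^{-2/3}\asymp\eps\rho^2$.

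A \emph{code} has a future part and a past part. The future part is either a sequence $(N_n)_{n\ge0}$ of integers $N_n\ge N_*$, or a number $\eta_0^+\in[0,\eps\rho^2]$. The past part is either such a sequence $(N_n)_{n<0}$, or such a number $\eta_0^-$. The code determines a set of indices $I$, which is $\ZZ$, $\ZZ_{\ge0}$, $\ZZ_{\le0}$ or $\{0\}$. Given $z_n=(s_n,c_n)$ for $n\in I$, put
\[
\eta_n^+=\eta^+_{N_n}(z_n,z_{n+1}),\qquad \eta^-_{n+1}=\eta^-_{N_n}(z_n,z_{n+1})\qquad(n,n+1\in I).
\]
Consider the equations
\begin{align}
D(z_n)&=\eta_n^--\eta_n^+&&(n\in I),\label{E1}\\
c^-(z_{n+1})-c^+(z_n)&=R_{N_n}(z_n,z_{n+1})&&(n,n+1\in I).\label{E2}
\end{align}
The first one says that $\gamma^-(z_n,\eta_n^-)=\gamma^+(z_n,\eta_n^+)$. By Proposition~\ref{shil}, every real solution in $\mathcal B$ is an orbit of \eqref{ham}.

\begin{proposition}\label{shadow}
For large $G_0$ there is a nonempty open set $U\subset\RR/2\pi\ZZ\times\RR$ with the following property. For every code and every $c\in U$, equations \eqref{E1}--\eqref{E2} have a real solution with $c_0=c$, $s_n\in[-1,8]$ and $|c_n-\bar c_n|\le\eps/\rho$.
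\end{proposition}

\begin{proof}
\emph{Step 1: linearization along the chain.} Take signs $\varsigma_n=\pm1$. Let $\bar s_n\in[0,2\pi)$ be the point where $L_1(\bar c_n)e^{is}+L_{-1}(\bar c_n)e^{-is}$ equals $\varsigma_n\AAA(\bar c_n)$. Put
\[
s_n=\bar s_n+x_n,\qquad c_n=\bar c_n+\eps y_n,\qquad J_n^\pm=\pa_c\bar c^{\,\pm}(\bar c_n).
\]
Below, $\AAA$ and its partial derivatives $\AAA_\al,\AAA_G=\Ot(\eps)$ are evaluated at $\bar c_n$. For complex $|x_n|\le2\rho$ and $y_n=\Ot(1/\rho)$, Theorem~\ref{split} and Taylor's formula give
\begin{align*}
\pa_sL(z_n)&=-\varsigma_n\AAA\,x_n+\Ot(\eps\rho^2),\\
c^-(z_n)&=\bar c^{\,-}(\bar c_n)+\eps J_n^-y_n-\varsigma_n(0,\AAA_\al)+\Ot(\eps)x_n+\Ot(\eps\rho^2),\\
c^+(z_n)&=\bar c^{\,+}(\bar c_n)+\eps J_n^+y_n-\varsigma_n(\AAA_G,0)+\Ot(\eps)x_n+\Ot(\eps\rho^2),
\end{align*}
with real-analytic error terms. Since $\AAA\approx\eps$, equation \eqref{E1} has the form $x_n=\RRR_n$ with $\RRR_n=\Ot(\rho^2)$. Substitute this in the terms $\Ot(\eps)x_n$, and put $\hat Y_n=J_n^-y_n-\varsigma_n(0,\AAA_\al)/\eps$. By \eqref{inv}, equation \eqref{E2} becomes
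\begin{gather*}
\hat Y_{n+1}=K_n\hat Y_n+\varsigma_n\hat v_n+\Ot(\rho^2),\\
K_n=J_n^+(J_n^-)^{-1},\qquad \eps\hat v_n=K_n(0,\AAA_\al)-(\AAA_G,0).
\end{gather*}
Both $J_n^\pm$ have determinant $1-\pa_\al\pa_GL_0$, so $\det K_n=1$. The upper right entry of $K_n$ is
\[
-\frac{\pa_G^2L_0}{1-\pa_\al\pa_GL_0}=-4\varkappa G_0^{-5}(1+o(1)).
\]
The vectors $T_n=J_n^-c'(\phi_n)$ and $(0,1/\al'(\phi_n))$ form a basis of determinant one. Differentiating \eqref{inv} gives $K_nT_n=J_n^+c'(\phi_n)=T_{n+1}+O(\eps^3)$. Moreover,
\[
\eps\det(K_nT_n,\hat v_n)=\al'\AAA_\al+G'\AAA_G\approx\eps
\]
by Proposition~\ref{chain}. Let $Y_n$ be the coordinates of $\hat Y_n$ in this basis. The system is then equivalent to
\begin{equation}\label{sys}
x_n=\RRR_n,\qquad Y_{n+1}=\begin{pmatrix}1&b_n\\0&1\end{pmatrix}Y_n+\varsigma_nv_n+\RRR_n'.
\end{equation}
Here $b_n$ and $v_n$ are $Q$-periodic, $b_n=-4\varkappa G_0^{-5}(1+o(1))$, $v_n=\Ot(1)$, and the second component satisfies $v_{n,2}\approx1$.

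The remainders $\RRR_n,\RRR'_n$ depend only on the variables and signs of index $k$ with $|k-n|\le2$. They are holomorphic and $\Ot(\rho^2)$ for $|x_k|\le2\rho$, $|Y_k|\le2/\rho$. On the real boxes of half this size they thus have Lipschitz constant $\Ot(\rho)$. Extend them to all real arguments by composing with the nearest point projection onto these boxes.

\emph{Step 2: prescribed signs.} Fix $Y_0$ and the signs, and use the norm $\sup_n4^{-|n|}(|x_n|+|Y_n|)$. The matrices in \eqref{sys} and their inverses have norm at most $2$. So the operator that solves the linear recursion from $n=0$, in both directions, is bounded by an absolute constant. The extended system therefore has a unique solution, by contraction.

Suppose that two sequences of signs agree for $-m\le n<m$. The two solutions are then $\Ot(4^{-m})$ apart in this norm. For $-m\le n<m$, the values of $\RRR'_n$ differ by $\Ot(\rho\,4^{|n|-m})$, and the terms $\varsigma_nv_n$ coincide. Solving the linear recursion again, we find that
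\begin{equation}\label{local}
\text{the two values of $Y_{\pm m}$ differ by }\Ot(\rho).
\end{equation}

\emph{Step 3: choice of the signs.} For $jQ\le n<(j+1)Q$ take $\varsigma_n=\hat\varsigma_j\operatorname{sign}v_{n,2}$, with $\hat\varsigma_j=\pm1$. Then
\[
Y_{(j+1)Q}=KY_{jQ}+\hat\varsigma_jV+\Ot(\rho^2),\qquad K=\begin{pmatrix}1&b\\0&1\end{pmatrix},
\]
where $b=\sum b_n\approx1$, $V=\Ot(1)$ and $V_2=\sum|v_{n,2}|\approx1$, the sums being over one period. Write $Y=X_1(K-\mathrm{Id})V+X_2V$ and $X_3=X_2+X_1/10$. This change of coordinates and its inverse are $\Ot(1)$. Up to errors $\Ot(\rho^2)$, one block acts by
\[
X_1\mapsto\tfrac9{10}X_1+X_3,\qquad X_3\mapsto X_3+\hat\varsigma_j+\tfrac1{10}X_2 .
\]
On the box $|X_1|\le30$, $|X_3|\le2$ we have $|X_2|\le5$. Suppose that we know a number $\tilde X_3$ within $1/10$ of $X_3$. Choose $\hat\varsigma_j=1$ if $\tilde X_3\le0$, and $\hat\varsigma_j=-1$ otherwise. The new point satisfies $|X_1|\le29+o(1)$ and $|X_3|\le1.6+o(1)$, so it stays in the box. The same rule works for the backward recursion, with $(K^{-1},-K^{-1}V)$ in place of $(K,V)$.

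Let $|Y_0|<\rho$, and choose $\hat\varsigma_0$ and $\hat\varsigma_{-1}$ using $\tilde X_3=0$. Then $\varsigma_0$ does not depend on the code, and the condition $|Y_0|<\rho$ defines an open set $U$ of values of $c_0$.

Suppose that the signs have been chosen for $-jQ\le n<jQ$. Complete them arbitrarily and solve \eqref{sys}. Use the resulting values of $Y_{\pm jQ}$ to choose $\hat\varsigma_j$ and $\hat\varsigma_{-j-1}$, ignoring indices outside $I$. This defines all the signs by induction. By \eqref{local}, the values used at each stage are within $\Ot(\rho)$ of those of the final solution. Hence the final solution has every $Y_{jQ}$ in the forward or the backward box. So $Y_n=\Ot(1)$ and $x_n=\Ot(\rho^2)$ for all $n$, and it solves the original system.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The sets $P^\pm$ lie in countable unions of three-dimensional manifolds, by the stable manifold theorem at infinity \cite[Theorem 2.1]{GMSS}. So only the lower bounds need a proof.

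Put $\mathcal N=\{N_*+10k:0\le k<N_*\}$ and $\Theta=N_*\rho^{-3}$. To each type of final motion we attach a space of half-codes:
\begin{itemize}
\item $\mathcal C_P=\{0\}$ and $\mathcal C_H=(0,\eps\rho^2]$;
\item $\mathcal C_B$ consists of all one-sided sequences in $\mathcal N$;
\item $\mathcal C_{OS}$ consists of the sequences with entry $kN_*$ at position $k^2$, for each $k\ge1$, and all other entries in $\mathcal N$.
\end{itemize}
Two sequences that first differ at position $m$ are at distance $\Theta^{-m}$. The uniform measure gives mass $N_*^{-m+O(\sqrt m)}$ to a cylinder of length $m$, and $\log N_*/\log\Theta\ge1-2\nu$. Apply the mass distribution principle to product measures. It gives
\begin{equation}\label{dimcode}
\dim(\mathcal C_X\times\mathcal C_Y)\ge(1-2\nu)\,k_{XY},
\end{equation}
where $X,Y\in\{H,P,B,OS\}$ and $k_{XY}\in\{0,1,2\}$ counts those of $X,Y$ that differ from $P$.

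For each $c\in U$ and each code in $\mathcal C_X\times\mathcal C_Y$, take the solution given by Proposition~\ref{shadow}. By Proposition~\ref{shil}, its orbit belongs to $X^-\cap Y^+$. Put $w_n=(z_n,\eta_n^-/\eps)$. We claim that the code is a well-defined Lipschitz function of $w_0$.

For a half-code in $\mathcal C_H$ this is clear, since $\eta_0^+=\eta_0^--D(z_0)$. Now consider two solutions with the same $N_n=N$, and denote differences by $\Delta$. We have $\pa_zD=\Ot(\eps)$, so $\Delta\eta_n^+=\Ot(\eps)|\Delta w_n|$. We also have $\pa_cc^-=\mathrm{Id}+o(1)$ and $\pa_sc^-=\Ot(\eps)$, so \eqref{E2} gives
\[
|\Delta c_{n+1}|\le\Ot(1)|\Delta z_n|+\Ot(\eps)|\Delta s_{n+1}|.
\]
By Proposition~\ref{shil}(2) and the mean value theorem,
\[
|\Delta s_{n+1}|\le\Ot(\eps N^{5/3})|\Delta w_n|+\Ot(1)|\Delta c_{n+1}|.
\]
Finally, $\Delta\eta^-_{n+1}=\Ot(\eps)(|\Delta z_n|+|\Delta z_{n+1}|)$. Since $\eps N_*^{5/3}\asymp N_*\rho^{-2}$, these estimates yield
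\[
|\Delta w_{n+1}|\le\Ot(\eps N^{5/3})|\Delta w_n|\le\frac\Theta2\Big(\frac N{11N_*}\Big)^{5/3}|\Delta w_n| .
\]
The product of the factors $k^{5/3}$ over $k^2\le m$ is at most $C2^m$. So if two future sequences first differ at position $m$, then $|\Delta w_m|\le C\Theta^m|\Delta w_0|$.

For $N\in\mathcal N$, consider the initial points $w$ of the arcs of Proposition~\ref{shil}(1) with duration $2\pi N$ and with $z,z'$ in the closed boxes of Proposition~\ref{shadow}. These finitely many sets are compact and pairwise disjoint. Hence $|\Delta w_m|$ is bounded below by a positive number independent of $m$. This proves the claim for the future part. The past part is symmetric.

The set of the points $w_0$ therefore meets each plane $\{c_0=c\}$, $c\in U$, in a set that has $\mathcal C_X\times\mathcal C_Y$ as a Lipschitz image. If a subset of $\RR^4$ meets all these planes in dimension at least $d$, then it has dimension at least $d+2$ \cite[Theorem 7.7]{Ma}. By \eqref{dimcode} and Proposition~\ref{shil}(4),
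\[
\dim(X^-\cap Y^+)\ge2+(1-2\nu)\,k_{XY}.
\]
Since $\nu>0$ is arbitrary, the theorem follows.
\end{proof}

\section{A Shilnikov lemma: proof of Proposition~\ref{shil}}\label{sec:shil}

In this section we use normalized units, also for $\eta$. Time is denoted by $u$, and $\lambda=1+|u|$. Let $T\ge\eps^{-1/2}$ and $h_T=\frac12(\pi/T)^{2/3}$, so that ellipses of energy $-h_T$ have period $2T$.

\subsection{Osculating elements near infinity}

Let $(\sigma,h,\al,g)$ be the osculating time of pericenter, energy, argument of the pericenter and angular momentum.

\begin{lemma}\label{half}
There is $\theta>0$ such that the following holds for $z$ as in Theorem~\ref{split}(1) and complex $\eta$ with $\operatorname{dist}(\eta,[-h_T,h_T])<\theta T^{-2/3}$. The orbit of $\gamma^\pm(z,\eta)$ exists for $0\le\pm u\le T$. Its elements are real-analytic in $(z,\eta)$, and
\[
|r|\asymp\lambda^{2/3},\qquad \sigma=G_0^{-3}(s+o(1)).
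\]
At $u=\pm T$ we have $h=\eta+o(T^{-2/3})$ and $(\al,G_0g)=c^\pm(z)+\Ot(T^{-2/3})$.
\end{lemma}

\begin{proof}
With $\mathsf e=\sqrt{1+2hg^2}$, Keplerian motion is given by $q=\xi_1^2$, $\bar q=\xi_2^2$, where
\begin{gather*}
\xi_{1,2}=e^{\pm i\al/2}\Big(\frac{g\cosh(\tau\sqrt{h/2})}{\sqrt{1+\mathsf e}}\pm\frac{i\sqrt{1+\mathsf e}}2\,\frac{\sinh(\tau\sqrt{h/2})}{\sqrt{h/2}}\Big),\\
u-\sigma=\int_0^\tau\xi_1\xi_2\,d\tau .
\end{gather*}
For $|u|\le T$, consider the convex domain
\[
|\sigma|,\ |g-1|<4\theta,\qquad|\Im\al|<3,\qquad\operatorname{dist}(h,[-h_T,h_T])<4\theta\lambda^{-2/3}.
\]
Rescale $(u-\sigma,h,g,\xi_j)$ by the factors $(\lambda^{-1},\lambda^{2/3},\lambda^{-1/3},\lambda^{-1/3})$. The data $(u-\sigma,h,g)$ then lie in an $O(\theta)$-neighborhood of a fixed compact set of real data. On that set $\mathsf e^2\ge1/2$, the time from the pericenter is at most half a period, and this time and $g$ do not vanish together. So $\xi_1\xi_2\neq0$ there. By the implicit function theorem, for small $\theta$ the $\xi_j$ are holomorphic on our domain, with $|\xi_j|\asymp\lambda^{1/3}$.

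The center of mass is at the origin, so the perturbation of the Kepler potential is a holomorphic function $\mathcal W=O(G_0^{-4}\lambda^{-2})$ of the elements. They evolve by the canonical equations
\[
\dot\sigma=\pa_h\mathcal W,\quad\dot h=-\pa_\sigma\mathcal W,\quad\dot\al=-\pa_g\mathcal W,\quad\dot g=\pa_\al\mathcal W .
\]
On the domain with $3\theta$ in place of $4\theta$ and $|\Im\al|<2$, each derivative in $h$ costs a factor $O(\lambda^{2/3})$, and any other derivative costs $O(1)$.

For $\eta=0$, Theorem~\ref{split} gives $h=O(G_0^{-4}\lambda^{-2})$. The other elements then move by $O(G_0^{-4})$, and $(\al,g)$ is within $O(\lambda^{-1})$ of its limit.

For general $\eta$, let $\Delta$ denote the difference from this solution. Let $\mathsf K$ be the supremum of $|\Delta h|+|\Delta\al|+|\Delta g|+\lambda^{-1/3}|\Delta\sigma|$ over a time interval, starting at $0$, on which the solution stays in the smaller domain. Then
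\[
|\Delta\dot h|+|\Delta\dot\al|+|\Delta\dot g|\le CG_0^{-4}\mathsf K\lambda^{-4/3},\qquad|\Delta\dot\sigma|\le CG_0^{-4}\mathsf K\lambda^{-2/3}.
\]
Initially $\Delta h=\eta$ and the other differences are $O(\eta)$. So $\mathsf K=O(\eta)$, $\Delta h=\eta(1+O(G_0^{-4}))$ and $\Delta\sigma=O(T^{-1/3})$. These bounds keep the solution strictly inside the domain up to $|u|=T$, and they give the lemma.
\end{proof}

\subsection{Matching at the apocenter}

\begin{proof}[Proof of Proposition~\ref{shil}]
Take $T=\pi N/G_0^3$. Follow $\gamma^+(z,\eta^+)$ forward, and $\gamma^-(z',\eta^-)$ backward, for time $T$. Mark their final elements with $+$ and $-$, each in its own time origin. The two arcs form one orbit of duration $2T$ if their elements $(\al,g)$ agree and
\begin{equation}\label{match}
h^+=h^-=\mathfrak h(2T+\sigma^--\sigma^+).
\end{equation}
Here $\mathfrak h(\Pi)=-\frac12(2\pi/\Pi)^{2/3}$ is the energy of an ellipse of period $\Pi$.

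By Lemma~\ref{half}, equations \eqref{match} have the form $\eta^\pm=-h_T+o(T^{-2/3})$, with right sides holomorphic for $|\eta^\pm+h_T|<\theta T^{-2/3}$. The fixed point principle gives their solution $\eta_N^\pm$. The agreement of $(\al,g)$ is then an equation $c^-(z')-c^+(z)=R_N$ with $R_N=\Ot(N^{-2/3})$.

The bound on $|q|$ follows from Lemma~\ref{half}. The lemma also shows that the arc has $r\le1$ only during bounded intervals of normalized time at its two ends. During the second one, the osculating time of pericenter is $2\pi N+s'+o(1)$ in the original units. Since $|s'|<15$, the initial point determines $N$ up to an error less than $10$. The same holds for the final point. This proves item 1.

For item 2, differentiate $h^+=\mathfrak h(2T+\sigma^--\sigma^+)$ with respect to $z'$. Cauchy's estimates give $\pa_\eta h^+=1+o(1)$. Along the solution of \eqref{match} they also give $\pa_{s'}(\sigma^--\sigma^+)=G_0^{-3}(1+o(1))$ and $\pa_{c'}(\sigma^--\sigma^+)=O(1)$. Since $\mathfrak h'\asymp T^{-5/3}$, the estimates for $\eta^+_N$ follow. Those for $\eta_N^-$ are symmetric.

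For item 3, choose $T$ with $h_T=\eta$. At time $T$ the orbit of $\gamma^+(z,\eta)$ has $h=\eta(1+o(1))$, $r\asymp1/\eta$ and $\dot r>0$. As long as $\eta/2\le h\le2\eta$,
\[
\frac{d^2}{du^2}\frac{r^2}2=2h+\frac1r+O(r^{-3})\ge\eta,\qquad|\dot h|\le Cr^{-4}\eta^{1/2}.
\]
Thus $r^2\ge r(T)^2+\eta(u-T)^2$, and the total variation of $h$ is $O(\eta^3)$. So $r\to\infty$ and $h$ has a positive limit. The case of $\gamma^-$ is symmetric.

For item 4, use the parameters $(s/G_0^3,\al,G/G_0,\eta)$ and the coordinates $(\sigma,\al,g,h)$. By Theorem~\ref{split}(1) and Cauchy's estimates, the Jacobian has the block form $\left(\begin{smallmatrix}\mathrm{Id}+o(1)&O(1)\\o(1)&1\end{smallmatrix}\right)$, which is invertible.
\end{proof}

\appendix

\section{The splitting potential: proof of Theorem~\ref{split}}\label{app:split}

\subsection{Complex parabolas}

Use the Levi-Civita coordinates $q=\xi_1^2$, $\bar q=\xi_2^2$, regarded as independent complex variables, with conjugate momenta $P_1,P_2$. Then $r=\xi_1\xi_2$, $e^{i\vartheta}=\xi_1/\xi_2$ and $H=(k-w)/r$, where
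\[
k=\frac{P_1P_2}2-1=rh,\qquad w=\sum_jm_j\Big(1-\frac{q_j}{\xi_1^2}\Big)^{-1/2}\Big(1-\frac{\bar q_j}{\xi_2^2}\Big)^{-1/2}-1 .
\]
Put $\iota_1=i$, $\iota_2=-i$, $j'=3-j$ and $w_j=\xi_j\pa_{\xi_j}w-w$. We have $2r\dot r=\sum\xi_jP_j$, $2\GG=\sum\iota_j\xi_jP_j$, and
\[
\dot\xi_j=\frac{P_{j'}}{2r},\qquad\dot P_j=\frac{k+w_j}{r\xi_j},\qquad\dot h=\frac1r\sum_jw_j\frac{\dot\xi_j}{\xi_j}.
\]
Since $\sum m_jq_j=0$, the functions $w,w_j$ are $O(|\xi_1|^{-4}+|\xi_2|^{-4})$ when both $|\xi_j|$ are large.

For $c\in\DD$, the Keplerian parabolas are
\begin{gather*}
\xi_j^0=\frac G{\sqrt2}e^{\iota_j\al/2}A_j,\qquad P_j^0=-\sqrt2\,\iota_je^{-\iota_j\al/2},\qquad A_j=1+\iota_j\tau,\\
\frac12\Big(\tau+\frac{\tau^3}3\Big)=u=u_0+\frac{t-t_0}{G^3}.
\end{gather*}
We take $t_0$ real and $u_0$ in the rhombus $|\Re u_0|<\frac1{10}(\frac13-|\Im u_0|)$. We use the branch $\tau=2\sinh(\frac13\operatorname{arcsinh}3u)$, cut along $\pm i[\frac13,\infty)$. Its image stays away from $\pm2i$, and
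\begin{equation}\label{sing}
u-\frac{\iota_j}3=-\frac{\iota_j}2A_j^2\Big(1-\frac{A_j}3\Big).
\end{equation}
So $|A_j|\asymp\min(|u-\iota_j/3|^{1/2},|u-\iota_j/3|^{1/3})$. For real $t$ the point $u$ avoids the cuts, and $|u-\iota_j/3|\asymp|u_0-\iota_j/3|+|u-u_0|$, because $|\arg G^3|<1/3$.

Let $\tau_0=\tau(u_0)$, and let $\ell$ be the arc length from $\tau_0$ along the path of $\tau$. Integrating $|d\tau|=2|du|/|A_1A_2|$ gives
\begin{equation}\label{geom}
|A_j|\asymp|A_j(\tau_0)|+\ell,\qquad|A_1A_2|\ge C^{-1}\ell(1+\ell).
\end{equation}
Put $d=\min_j|A_j|$ and $d_0=d(\tau_0)$, so that $d_0^2\asymp\frac13-|\Im u_0|$. Also put
\[
\varpi=\min(d^{-1/2},d^{-4}),\qquad\Omega=\sum_j|\xi_j^0|^{-4}=\sum_j\frac{|a_j|^2}{|A_j|^4},\qquad a_j=2G^{-2}e^{-\iota_j\al}.
\]
Call $(u_0,c)$ \emph{$\delta$-admissible} if $\Omega\le\delta\varpi$ along the whole path and $\delta\le\delta_0d_0^{1/2}$. Here $\delta_0$ is a small constant, to be fixed in the next two subsections. Since $|a_j|\le3/G_0$ on $\DD$, the following cases are admissible.
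\begin{itemize}
\item[(a)] $|u_0|\le1/100$, with $\delta=C(|a_1|+|a_2|)^2$.
\item[(b)] $|\Im u_0|<v_*=\frac13-G_0^{-1/2}$, with $\delta=G_0^{-3/4}$. Indeed, $\Omega\le CG_0^{-2}d_0^{-7/2}\varpi\le CG_0^{-9/8}\varpi$.
\item[(c)] $|Ge^{-i\al}|\le Z$ and $0\le\Im u_0<\frac13-y_0G_0^{-3}$, with $\delta=G_0^{-3/4}$, where $y_0$ is a large constant depending on $Z$. Indeed, $|a_1|\le CZG_0^{-3}$ and $|A_2|\asymp1+\ell$, so $\Omega\le C(Z^2y_0^{-7/4}G_0^{-3/4}+G_0^{-2})\varpi$.
\end{itemize}

\subsection{Parabolic half-orbits}

Write $\xi_j=\xi_j^0(1+x_j)$ and $P_j=P_j^0(1+y_j)$.

\begin{lemma}\label{halfline}
Let $(u_0,c)$ be $\delta$-admissible, and let $x_*,\beta\in\CC$ be small. On each half-line $\pm(t-t_0)\ge0$ there is a solution with $x_1=x_2=x_*$ at $t_0$ and $1+y_j\to e^{-\iota_j\beta/2}$ at infinity. It satisfies
\begin{gather*}
|x_j|\le C(|x_*|+|\beta|+\delta),\qquad|k|\le C\delta\varpi,\\
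|y_j-y_j(\pm\infty)|\le C\delta\min(|A_j|^{-1/2},\ell^{-4}).
\end{gather*}
It does not depend on the choice of $\delta$, and it is analytic in $(t_0,u_0,c,x_*,\beta)$.
\end{lemma}

\begin{proof}
Put $\Pi=(1+x_1)(1+x_2)$, and denote $d/d\tau$ by a prime. The equations are
\begin{gather*}
\Big(\frac k{A_1A_2\Pi}\Big)'=\frac1{A_1A_2\Pi^2}\sum_j\frac{\iota_jw_j(1+y_{j'})}{A_j(1+x_j)},\qquad y_j'=\frac{\iota_j(k+w_j)}{A_j(1+x_j)\Pi},\\
(A_jx_j)'=\iota_j(f_j-x_1-x_2),\qquad f_j=\frac{1+y_{j'}}\Pi-1+x_1+x_2=\frac{y_{j'}}\Pi+O(|x|^2).
\end{gather*}
Start from continuous functions $x,y$ bounded by a small constant $\theta$, and define a new pair in three steps.

First, integrate the equation for $k$ from infinity. By \eqref{geom},
\[
|k|\le C\delta\int_\ell^\infty\frac{\varpi}{d}\,d\ell\le C\delta\varpi .
\]
Second, integrate the equations for $y_j$ from infinity. This gives the stated bound for the new $y_j$. In particular $|y_j|\le C(|\beta|+\delta_0)$.

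Third, compute $f_j$ from the old $x$ and the new $y$, and solve the linear system for the new $x$ from $\tau_0$. With $n=A_1x_1+A_2x_2$, its solution satisfies
\[
n'=\sum_j\iota_jf_j,\qquad(A_j^2A_{j'}x_j)'=\iota_jA_j(A_{j'}f_j-n).
\]
Let $\mathsf K=|x_*|+|\beta|+\delta+\|x_{\rm old}\|_\infty^2$. Then $|f_j|\le C\mathsf K(1+|A_{j'}|^{-1/2})$, so $|n|+|A_{j'}f_j|\le C\mathsf K(1+\ell)$. By \eqref{geom},
\[
|x_j|\le C|x_*|+C\mathsf K\,\frac{\ell(1+\ell)}{|A_1A_2|}\le C\mathsf K .
\]

For small $\theta$, and then small $\delta_0,x_*,\beta$, the fixed point principle applies to this map, and the fixed point obeys the stated bounds. At the fixed point, $k$ and $P_1P_2/2-1$ have the same derivative $\sum(k+w_j)\xi_j'/\xi_j$, and both tend to zero. So they coincide, and we have a solution of the original equations. Analyticity in $t_0$ holds because $q_0$ is analytic.
\end{proof}

\subsection{Broken orbits and their action}

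Take the backward half-orbit with parameters $(x_*,0)$ and the forward one with parameters $(x_*,\beta)$. They have the same position at $t_0$. Denote jumps at $t_0$ by $[\,\cdot\,]$. We impose $[\dot r]=0$ and $\GG(+\infty)=G$. By Lemma~\ref{halfline}, $A_j(y_j-y_j(\pm\infty))=O(\delta)$ at $\tau_0$. Also $\GG'=O(G\Omega)$. So the two conditions read
\[
\beta=O(\beta^2+\delta),\qquad x_*+\tau_0\beta/2=O(|x_*|^2+|\beta|^2+\delta),
\]
with holomorphic right sides. For small $\delta_0$ they have a unique small solution, and $x_*,\beta=O(\delta)$. We call the result the \emph{broken orbit} of $(t_0,u_0,c)$.

The limits of $P_j$ identify the asymptotic elements: $c^-=(\al,G^-)$ for some $G^-$, and $c^+=(\al+\beta,G)$. At $t_0$ the polar angle is $\vartheta=\al+2\arctan\tau_0$, and $\GG=G(1+O(\delta))$ on both sides. Define
\[
\Lambda(t_0,u_0,c)=-\int_\RR\big(\xi_1\dot P_1+\xi_2\dot P_2+H\big)\,dt-G\beta ,
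\]
with no contribution from the jump. The integral converges by Lemma~\ref{halfline}. The function $\Lambda$ is real-analytic, and $2\pi$-periodic in $t_0$ and $\al$.

On each half-line, the variation of the integral term is the boundary term $-\sum\xi_j\,dP_j-H\,dt$. Since $y_j-y_j(\pm\infty)=O(\ell^{-4})$, the two ends at infinity contribute $G\,d(\al+\beta)-G^-d\al$. Since $\sum\xi_j[P_j]=0$, the two ends at $t_0$ contribute
\[
-\sum_j[P_j]\,d\xi_j+[H]\,dt_0=-[\GG]\,d\vartheta+[H]\,dt_0 .
\]
Therefore
\begin{equation}\label{dL}
d\Lambda=(G-G^-)\,d\al-\beta\,dG-[\GG]\,d\vartheta+[H]\,dt_0 .
\end{equation}
We have $[H]=[h]=[\GG^2]/(2r^2)$ and $\pa_{u_0}\vartheta=G^4/(\xi_1^0\xi_2^0)^2$. So \eqref{dL} gives the transport equation
\begin{equation}\label{transport}
\pa_{t_0}\Lambda+(1+\varrho)G^{-3}\pa_{u_0}\Lambda=0,\qquad\varrho=O(\delta).
\end{equation}
Here $1+\varrho$ is the mean of the two values of $\GG$ at $t_0$, divided by $G(1+x_*)^4$. It is real-analytic and periodic in $t_0$ and $\al$.

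Now repeat the construction with $w$ multiplied by $\lambda\in[0,1]$. The same variation formula gives $\pa_\lambda\Lambda=\int w\,dt/r=G\int w\,d\tau/\Pi$ along the broken orbit, and $\Lambda=0$ for $\lambda=0$. Since $x_j=O(\delta)$,
\begin{equation}\label{meln}
\Lambda=G\int w(\xi_1^0,\xi_2^0,t)\,d\tau+O\Big(G_0\,\delta\int\Omega\,d\ell\Big).
\end{equation}
In particular $|\Lambda|\le G_0$.

\subsection{Straightening the transport equation}

In this subsection $\delta=G_0^{-3/4}$. Restrict to $(t_0,u_0)=(t,iv)$ with $|v|<v_*$, and extend $\varrho$ by zero to all $(t,v)\in\RR^2$. Then \eqref{transport} says that $\Lambda$ is annihilated by
\[
\mathcal X=\pa_t-i(1+\varrho)G^{-3}\pa_v .
\]
This is a Beltrami equation. In the coordinate $t-iG_0^3v$ its coefficient is holomorphic in $c$ and has modulus at most $1/2$. In the coordinate $\sigma=t-iG^3v$ its coefficient is $O(\delta)$.

We use the Ahlfors--Bers theorem \cite{AB}. A Beltrami equation on the plane whose coefficient has supremum norm less than one has a unique quasiconformal solution with prescribed distinct values at two points. That solution depends holomorphically on holomorphic parameters of the coefficient. Every local $\mathcal C^1$ solution is a holomorphic function of it.

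Let $\Psi$ be the solution of $\mathcal X\Psi=0$ with $\Psi(0,0)=0$ and $\Psi(2\pi,0)=2\pi$. It conjugates the shift $t\mapsto t+2\pi$ to a conformal automorphism of $\CC$ without fixed points. Hence $\Psi(t+2\pi,v)=\Psi(t,v)+2\pi$. For real $c$, uniqueness gives $\overline{\Psi(t,-v)}=\Psi(t,v)$.

Viewed as a function of $\sigma$, the map $\Psi$ satisfies
\begin{equation}\label{dist}
|\Psi(\sigma)-\Psi(\sigma')-(\sigma-\sigma')|\le C\delta(1+|\sigma-\sigma'|).
\end{equation}
It is enough to check this for $|\sigma-\sigma'|\le1$. Multiply the Beltrami coefficient by a complex number $\lambda$ with $|\lambda|\le1/(C\delta)$, so that its norm stays at most $1/2$. The corresponding maps $\Psi_\lambda(\sigma'+\cdot)-\Psi_\lambda(\sigma')$ fix $0$ and $2\pi$, so they belong to a fixed compact family. The Schwarz lemma in $\lambda$ gives \eqref{dist}.

It follows that $\Lambda=L(\Psi,c)$, where $L(\cdot,c)$ is $2\pi$-periodic, holomorphic and bounded by $G_0$ on the strip
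\[
|\Im s|<S=\tfrac13\Re G^3-CG_0^{5/2}.
\]
Thus $|L_k|\le G_0e^{-|k|S}$, which is the second estimate in item 2 of Theorem~\ref{split}.

Next we check the dependence on $c$. For $|t|,|G^3u|\le100$, let $\Sigma(t,u)$ be the first integral of the vector field in \eqref{transport} that equals $-G^3u$ at $t=0$. It is $O(\delta)$-close to $t-G^3u$ in the $\mathcal C^1$ norm of the variables $(t,G^3u)$. So $\Sigma(t,iv)$ is an injective solution of $\mathcal X\Sigma=0$, and $\Psi=\psi(\Sigma,c)$ with $\psi(\cdot,c)$ holomorphic. By \eqref{dist}, for $|\sigma|\le40$,
\[
\psi(\sigma,c)=\sigma+O(\delta),\qquad\Lambda(0,-\sigma/G^3,c)=L(\psi(\sigma,c),c).
\]
For real $v$, the value $\psi(-iG^3v,c)=\Psi(0,v)$ is holomorphic in $c$. The Taylor coefficients of $v\mapsto\psi(-iG^3v,c)$ are locally uniform limits of divided differences of these values. Hence $\psi$ is jointly holomorphic, and so are its inverse $\sigma(s,c)$ and $L$. They are real at real points, by the symmetry of $\Psi$.

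Define $\gamma^\pm(s,c)$ as the two states at $t=0$ of the broken orbit of $(0,-\sigma(s,c)/G^3,c)$. For $c\in\DD_0$, case (a) holds with $O(G_0^{-4})$ in place of $\delta$. Together with $\sigma=s+o(1)$, this gives the distance to the parabola and the bound on $h=k/r$ in item 1. Moreover,
\[
\pa_s\vartheta=-4G^{-3}(1+o(1)),\qquad\pa_c\vartheta=O(1),\qquad D=4G^{-3}(1+o(1))[\GG].
\]
Restricting \eqref{dL} to $t_0=0$ gives the three formulas of item 1.

\subsection{The mean and the first harmonic}

The function $\Psi(t,0)$ has bounded imaginary part, so $L_0=\av{\Lambda(\cdot,0,c)}+O(G_0e^{-S})$. Apply \eqref{meln} in case (a). The error is $O(G_0^{-7}e^{4|\Im\al|})$.

Expand $w$ in powers of $a_1/A_1^2$ and $a_2/A_2^2$, and average over $t_0$. The terms that contain only one of these two quantities integrate to zero, by the residue theorem. The term in $a_1a_2$ contributes
\[
\tfrac14Ga_1a_2\,\mu(1-\mu)\av{|q_0|^2}\int_\RR\frac{d\tau}{(1+\tau^2)^2}=\frac{\varkappa}{3G^3}.
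\]
The remaining terms contribute $O(G_0|a_1a_2|(|a_1|+|a_2|))=O(G_0^{-4})$. This completes item 2.

For item 3, put $\zeta=Ge^{-i\al}$ and assume $|\zeta|\le Z$. Take $u_0=iv$ with $y_0<G_0^3(\frac13-v)<3y_0$. Then $d_0\asymp G_0^{-3/2}$ and $\int\Omega\,d\ell=O(G_0^{-3/2})$. So $\Lambda=O(G_0^{-1/2})$, and the error in \eqref{meln} is $o(G_0^{-1/2})$.

Replacing the factors $(1-\bar q_j/\xi_2^2)^{-1/2}$ by $1$ changes $w$ by $O(|\xi_1\xi_2|^{-2}+|\xi_2|^{-4})$. This changes the main term of \eqref{meln} by $O(G_0^{-1})$. Put
\[
\hat y=G^3\big(\tfrac13-v\big),\qquad X=\hat y+i(t-t_0).
\]
By \eqref{sing}, $X=\frac12G^3A_1^2(1-A_1/3)$. For bounded $t-t_0$ we thus have
\[
(\xi_1^0)^{-2}=\frac\zeta X(1+o(1)),\qquad G\,d\tau=(1+o(1))\frac{dt}{\sqrt{2GX}} .
\]
For all real $t$ we have $G_0^{3/2}|A_1|\ge C^{-1}|X|^{1/3}$. So the integrand, multiplied by $\sqrt G$, is $O(|X|^{-5/3})\,dt$. Dominated convergence gives, uniformly in the parameters,
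\[
\sqrt{2G}\,\Lambda=\sum_{n\ge2}\frac{\Gamma(n+\frac12)}{\sqrt\pi\,n!}\,\zeta^n\int_\RR\frac{\sum_jm_jq_j(t)^n}{X^{n+1/2}}\,dt+o(1).
\]
The series converges absolutely because $y_0$ is large compared with $Z$. Laplace's formula $\int_\RR e^{it}(\hat y+it)^{-p}\,dt=2\pi e^{-\hat y}/\Gamma(p)$ now yields
\begin{equation}\label{first}
\sqrt{2G}\,\av{\Lambda\,e^{-it_0}}=2\sqrt\pi\,e^{-\hat y}F(\zeta)+o(1).
\end{equation}

To relate \eqref{first} to $L_1$, repeat the straightening on the larger strip $-v_*<v<\frac13-y_0G_0^{-3}$. This gives $\Lambda=\tilde L\circ\tilde\Psi$. On the line $v=\frac13-2y_0G_0^{-3}$, estimate \eqref{dist} gives $\tilde\Psi=\sigma+\chi_0+o(1)$, with $\chi_0(c)=O(G_0^{9/4})$ continuous in $c$. On a strip of fixed width around the image of this line, $\sqrt G\,\tilde L$ is bounded and holomorphic. Hence $\tilde L(\sigma+\chi_0)=\Lambda+o(G_0^{-1/2})$ on the line. Multiply by $e^{-i\sigma}=e^{-it}e^{\hat y-G^3/3}$, average, and use \eqref{first}:
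\[
e^{i\chi_0}\tilde L_1=\sqrt{2\pi/G}\;e^{-G^3/3}\big(F(\zeta)+o(1)\big).
\]

Finally, $L=\tilde L\circ\Phi$ with $\Phi=\tilde\Psi\circ\Psi^{-1}$. For $|\Im s|<S$, the function $\Phi(s)-s$ is holomorphic, periodic and $O(G_0^{9/4})$. On the real line it therefore differs from its mean $\chi_1(c)$ by $\Ot(e^{-S})$. Also $\tilde L'=\Ot(e^{-S})$ for $\Im s=O(G_0^{9/4})$. So $L_1=e^{i\chi_1}\tilde L_1+\Ot(e^{-2S})$. This proves item 3, with $e^\chi=e^{i(\chi_1-\chi_0)}\sqrt{2\pi/G}$. \qed

\section{Two lemmas on holomorphic functions}

\begin{lemma}\label{zeros}
For $\mu\in(0,1/2]$ and $e_0\in(0,1)$, the function $F$ has infinitely many zeros.
\end{lemma}

\begin{proof}
We have $F(\zeta)=(1-\mu)f(-\mu\zeta)+\mu f((1-\mu)\zeta)$, where $f(\zeta)=\av{e^{\zeta q_0-it}}$. Put $x=e^{iE}$ and $\beta_\pm=\frac12(1\pm\sqrt{1-e_0^2})$. Then
\[
q_0=\beta_+x+\beta_-/x-e_0,\qquad e^{-it}=x^{-1}e^{e_0(x-1/x)/2}.
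\]
Let $U=\beta_+\zeta+e_0/2$, $V=\beta_-\zeta-e_0/2$ and $\mathsf z=2\sqrt{UV}$. An integration by parts gives
\[
f(\zeta)=\frac{\zeta}{2\pi i}\oint e^{\zeta q_0-it}\,dq_0=\zeta e^{-e_0\zeta}\Big(\beta_+I_0(\mathsf z)-\beta_-\frac UV\,I_2(\mathsf z)\Big),
\]
where $I_0,I_2$ are modified Bessel functions. As $\zeta\to\pm\infty$ along the real line, $\mathsf z=e_0|\zeta|+O(1)$, and
\begin{gather*}
I_0(\mathsf z)\sim\frac{e^{\mathsf z}}{\sqrt{2\pi\mathsf z}},\qquad\frac{I_2}{I_0}=1-\frac2{e_0|\zeta|}+O(\zeta^{-2}),\\
\frac{\beta_-U}{\beta_+V}=1+\frac2{e_0\zeta}+O(\zeta^{-2}).
\end{gather*}
So $f$ is bounded as $\zeta\to+\infty$, while $|f|\asymp|\zeta|^{-1/2}e^{2e_0|\zeta|}$ as $\zeta\to-\infty$. Consequently
\[
|F(\zeta)|\asymp|\zeta|^{-1/2}e^{2e_0(1-\mu)|\zeta|}\qquad(\zeta\to-\infty).
\]
The function $F$ is entire of exponential type. If it had finitely many zeros, Hadamard's theorem would make it a polynomial times an exponential. The factor $|\zeta|^{-1/2}$ rules this out.
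\end{proof}

\begin{lemma}\label{cartan}
Let $2\le W\le\log G_0$ and $\Xi\ge1$. Let $f$ be $2\pi$-periodic and holomorphic for $|\Im\phi|<W$, with $|f|\le e^\Xi$. Assume that $|f(\phi^*)|\ge e^{-\Xi}$ at some point with $|\Im\phi^*|\le W-1$. Then, on each circle $\Im\phi=y$ with $|y|\le W-1$,
\[
\log|f|\ge-C\,\Xi\log^2G_0
\]
outside a set of length $G_0^{-5}$.
\end{lemma}

\begin{proof}
The function $U=\Xi-\log|f|$ is nonnegative and superharmonic. Its mean $m(y)$ over the circle $\Im\phi=y$ is therefore nonnegative and concave. The Poisson inequality in the strip $|\Im(\phi-\phi^*)|<1/2$ gives $m(\Im\phi^*+\frac12)\le CU(\phi^*)\le C\,\Xi$. By concavity, $m\le CW\Xi$ on $(-W,W)$. So every arc of length $1/6$ of our circle contains a point where $U\le CW\Xi$.

Cartan's estimate \cite[Chapter I, Theorem 11]{Le} says the following. Let $g$ be holomorphic in the unit disc, with $|g|\le e^K|g(0)|$ and $g(0)\neq0$, and let $0<\theta<1/2$. Then $\log|g/g(0)|\ge-CK\log(1/\theta)$ on the disc of radius $1/6$, outside discs whose radii add up to at most $\theta$.

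Cover the circle by $40$ arcs of length $1/6$. Apply this estimate at one such point of each arc, with $K=CW\Xi$ and $\theta=G_0^{-6}$.
\end{proof}

\end{document}
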